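# Offline Point Location in a Slab: A Simpler Proof and an $O(n(\lg\lg m)^3+m)$ Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chan and Pătraşcu showed that $n$ points can be located among $m$ sorted segments crossing a slab in deterministic time $n\cdot2^{O(\sqrt{\lg\lg m})}+O(m)$ on the standard word RAM. We give a short, self-contained proof of their theorem. It uses one ternary search tree and one recursion, which performs $2k$ search steps as two runs of $k$ steps at half the precision. The proof also gives the stronger bound $O(n(\lg\lg m)^3+m)$.

## 1. Introduction

In the *slab problem* we are given $n$ query points in the slab $0\le x\le\Delta$, and $m$ distinct segments across it. Segment $i$ joins $(0,a_i)$ to $(\Delta,b_i)$. The segments are noncrossing and sorted:
$$a_1\le\dots\le a_m,\qquad b_1\le\dots\le b_m.$$
We must find the *rank* of each query, the number of segments passing through or below it.

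Coordinates are nonnegative $O(w)$-bit integers. The machine is a word RAM with word size $w\ge\lg(n+m)$ and with addition, subtraction, multiplication, comparisons, shifts and bitwise operations. These take constant time on $O(w)$-bit integers, which we also call words. In running times, logarithms are understood to be at least 1.

**Theorem.** *The slab problem can be solved deterministically in $O(n(\lg\lg m)^3+m)$ time. In particular, it can be solved in $n\cdot2^{O(\sqrt{\lg\lg m})}+O(m)$ time.*

### Previous results

Binary search takes $O(\lg m)$ time per query. Chan and Pătraşcu [2] achieved $O(\min\{\lg m/\lg\lg m,\sqrt{w/\lg w}\})$ per query, even online. Their offline bound $n\cdot2^{O(\sqrt{\lg\lg m})}+O(m)$ is the main theorem of [3]. I know of no better bound and no other proof. Buchin and Mulzer [1] improved one application, Delaunay triangulation, by a method that does not solve the slab problem.

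### What is new

The proof in [3] recursively builds rounded geometric instances. To use only standard operations, it splits each slab into a center slab and two lateral slabs. These need separate geometric lemmas, and they triple the segments at each level. This recursive algorithm is then bootstrapped $\sqrt{\lg\lg m}$ times, with new parameters and a constant-factor loss in each round.

Here the segments are never rounded. After an initial scaling, all the geometry is in one inequality, which lets us add a third branch to binary search. The resulting tree stays fixed while we vary the precision of the queries. There are no rounded instances, no center and lateral cases, and no bootstrapping. A path in a fixed tree splits exactly in half, so the constant-factor loss also disappears. This is why the bound improves.

### Borrowed ideas

The principle that a search step should reduce either the number of segments or the coordinate range is from [2]. Our initial scaling is related to the center slabs of [3, 6]. Packing many queries in a word, and the sampling in Section 6, follow [3]. Regrouping packed data by transposition is due to Han [4], using the word transposition of Thorup [8]. The recursion on precision is modeled on the gcd algorithms of Lehmer, Knuth and Schönhage [5, 7]. Everything needed for the Theorem is proved below.

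Sections 2–5 prove the following statement, and Section 6 deduces the Theorem from it.

**Proposition.** *For some constant $c$, the slab problem can be solved in $O(n(\lg\lg m)^2+m^c)$ time.*

## 2. Scaling

Segment $i$ passes through or below $(x,y)$ exactly when the integer $\rho_i=\Delta y-(\Delta-x)a_i-xb_i$ is nonnegative. To avoid zero coefficients on the walls of the slab, let $K=a_m+b_m+1$ and use instead the *residual*
$$r_i=K\rho_i+(K-1-a_i-b_i).$$
It is nonnegative exactly when $\rho_i$ is. It has the form
$$r_i=t-ua_i-vb_i,$$
where the integers $t,u,v$ depend only on the query, and $u,v\ge1$. Hence $r_1>\dots>r_m$.

For each query, fix an index $i^*$ minimizing $|r_i|$. The rank is $i^*$ if $r_{i^*}\ge0$, and $i^*-1$ otherwise. This holds for any minimizer, so it suffices to find one.

Choose $W=O(w)$ so that $u,v,|r_i|<2^W$ for all queries and all $i$. Let $\ell\ge1$ be the least power of two with $2^\ell\ge m$, and set
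$$L=2\ell,\qquad h=\lceil W/\ell\rceil+1,\qquad B=2^h.$$
Then $L=O(\lg m)$, $hL=O(w)$, $B\ge4$ and $B^\ell\ge2^W$.

For each query, find the exponents $0\le e,f<\ell$ with $B^e\le u<B^{e+1}$ and $B^f\le v<B^{f+1}$. Binary search does this in $O(\lg L)$ time. Bucket the queries by $(e,f)$ and treat the $\ell^2$ classes separately.

Within a class, replace $u,v,a_i,b_i$ by $u/B^e,\ v/B^f,\ a_iB^e,\ b_iB^f$. The residuals are the same integers as before, and now $1\le u,v<B$. Put $\delta_{ij}=|a_i-a_j|+|b_i-b_j|$. Because $a_i-a_j$ and $b_i-b_j$ never have opposite signs,
$$\delta_{ij}\le|r_i-r_j|\le B\,\delta_{ij}.\tag{1}$$

## 3. The search tree

A node is a pair $\mu=(I,\sigma)$, where $I$ is a nonempty interval of indices and $\sigma$ is a scale. Its *pivot* is $p=\lfloor(\min I+\max I)/2\rfloor$. For a given query, write $z_\mu=r_p/\sigma$. The query *fits* $\mu$ if
$$i^*\in I\qquad\text{and}\qquad |r_i|\le\sigma\ \text{ for all } i\in I.$$

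The root is $(\{1,\dots,m\},B^\ell)$, which every query fits. Each node of depth less than $L$ has three children.

| Child | Interval | Scale | Condition |
|---|---|---|---|
| 0 (lower) | $\{i\in I: i\le p\}$ | $\sigma$ | $z_\mu\le0$ |
| 1 (zoom) | $\{i\in I:\delta_{ip}\le2\sigma/B^3\}$ | $\sigma/B$ | $-B^{-3}\le z_\mu\le B^{-3}$ |
| 2 (upper) | $\{i\in I: i\ge p\}$ | $\sigma$ | $z_\mu\ge0$ |

The zoom set is an interval containing $p$, since the $a_i$ and $b_i$ are sorted. The tree is the same for all queries in the class. We build it in $O(3^Lm)=2^{O(L)}$ time.

**Lemma 1.** *A query that fits $\mu$ and satisfies the condition of a child fits that child. If a query fits a leaf, then the leaf's interval has at most two elements.*

*Proof.* If $r_p\le0$, then $|r_i|>|r_p|$ for all $i>p$, so $i^*\le p$. This handles the lower child, and the upper child is symmetric.

Suppose $|r_p|\le\sigma/B^3$. Since $|r_{i^*}|\le|r_p|$, inequality (1) gives $\delta_{i^*p}\le2\sigma/B^3$. So $i^*$ is in the zoom interval. For every $i$ in that interval, (1) also gives
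$$|r_i|\le\sigma/B^3+2\sigma/B^2\le\sigma/B.$$

A path of length $L=2\ell$ has at least $\ell$ lower or upper steps, or else more than $\ell$ zooms. In the first case, $\max I-\min I$ is halved (rounding up) at least $\ell$ times, from at most $2^\ell$ to at most 1. In the second case the final scale is less than 1. The residuals are distinct integers, so then $|I|=1$. ∎

It remains to find, for each query, some leaf that it fits. Evaluating at most two residuals then gives its rank.

## 4. Sketches

The three conditions overlap, so approximate arithmetic is enough to choose a child. We will use $O(kh)$ bits of a query to descend $k$ levels.

Suppose a query fits $\mu$. A *$k$-sketch* of it at $\mu$ is a triple $(\tilde u,\tilde v,\tilde z)$ of multiples of $B^{-3k}$ that differs from $(u,v,z_\mu)$ by at most $B^{-3k}$ in each coordinate.

Given a 1-sketch, **the query fits child number $1+\operatorname{sgn}\tilde z$**. Indeed, $\tilde z<0$ implies $z_\mu\le0$, $\tilde z>0$ implies $z_\mu\ge0$, and $\tilde z=0$ implies $|z_\mu|\le B^{-3}$.

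The next lemma moves a sketch down the tree at the cost of half its precision.

**Lemma 2.** *Let $k\ge1$ and $\varepsilon=B^{-3k}$. Let $\nu$ be $\mu$ or a descendant at most $k$ levels below $\mu$. There are multiples $\tilde\alpha,\tilde\beta$ of $\varepsilon^2$ and an integer $\gamma$, independent of the query, with the following property. If a query fits both nodes and has $2k$-sketch $(\tilde u,\tilde v,\tilde z)$ at $\mu$, then rounding*
$$(\tilde u,\ \ \tilde v,\ \ \tilde\alpha\tilde u+\tilde\beta\tilde v+\gamma\tilde z)\tag{2}$$
*to the nearest multiples of $\varepsilon$ gives a $k$-sketch at $\nu$.*

*Proof.* Let $p,\sigma$ and $p',\sigma'$ be the pivots and scales of $\mu$ and $\nu$. Then $z_\nu=\alpha u+\beta v+\gamma z_\mu$, where
$$\alpha=\frac{a_p-a_{p'}}{\sigma'},\qquad \beta=\frac{b_p-b_{p'}}{\sigma'},\qquad \gamma=\frac{\sigma}{\sigma'}\le B^k.$$
Both pivots lie in the interval of $\mu$, so (1) gives $|\alpha|+|\beta|\le|r_p-r_{p'}|/\sigma'\le2\gamma$.

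Obtain $\tilde\alpha,\tilde\beta$ by rounding $\alpha,\beta$ toward zero to multiples of $\varepsilon^2$. We have $\tilde\alpha\tilde u-\alpha u=\tilde\alpha(\tilde u-u)+(\tilde\alpha-\alpha)u$, and likewise for $\beta$. So the third entry of (2) differs from $z_\nu$ by at most
$$(|\alpha|+|\beta|+\gamma+u+v)\,\varepsilon^2\le5B^k\varepsilon^2\le\varepsilon/2.$$
The first two entries have error at most $\varepsilon^2\le\varepsilon/2$. Rounding adds at most $\varepsilon/2$. ∎

This gives a recursion for descending $2k$ levels from $\mu$ with a $2k$-sketch. First derive a $k$-sketch at $\mu$ and descend $k$ levels, reaching a node $\nu$. Then, from the same $2k$-sketch, derive a $k$-sketch at $\nu$ and descend $k$ more levels. We now run this recursion on many queries at once.

## 5. Descending in batches

### Three word operations

View a word as $g$ fields of $F$ bits, $X=\sum_{j<g}X_j2^{jF}$, where $g$ is a power of two. With precomputed masks we can do the following.

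**Arithmetic.** Let $\lambda_0,\dots,\lambda_3$ be signed $O(w)$-bit integers. Suppose every $T_j=\lambda_0+\lambda_1X_j+\lambda_2Y_j+\lambda_3Z_j$ lies in $[0,2^F)$. By linearity, the word
$$\lambda_0\textstyle\sum_j2^{jF}+\lambda_1X+\lambda_2Y+\lambda_3Z$$
has fields $T_j$. A shift and a mask then drop any fixed number of low bits from every field. All this takes $O(1)$ time. It includes comparison with a constant $\theta$: if $0\le X_j,\theta<2^{F-1}$, the top bit of $X_j-\theta+2^{F-1}$ says whether $X_j\ge\theta$.

**Compression.** If each field holds a $b$-bit value, we can concatenate these values into a $gb$-bit integer in $\lg g$ constant-time rounds. A round shifts the values in all odd-numbered fields down next to those in the even-numbered fields. This halves the number of fields.

**Transposition.** We can transpose the $g\times g$ matrix formed by the fields of $g$ words in $O(g\lg g)$ time. There is one round for each $s=1,2,4,\dots,g/2$. For all $i,j$ whose bit of value $s$ is zero, swap field $j+s$ of word $i$ with field $j$ of word $i+s$. This takes $O(1)$ time per word and exchanges that bit between the row and column indices.

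### Packets

Let $k\le L$ be a power of two. Encode each entry $s$ of a $k$-sketch as the integer $(s+2)B^{3k}$. Since $-2\le s\le B+1$, this code lies in $[0,B^{5k})$.

A *$k$-packet at $\mu$* holds $k$-sketches at $\mu$ of $L/k$ queries. It consists of three words, one per coordinate, with fields of $7kh$ bits. Each word thus has $7hL=O(w)$ bits.

Lemma 2 can be applied to a whole $2k$-packet in $O(1)$ time. For an entry $s$ of (2), the new code is $\lfloor\varepsilon^3T\rfloor$, where
$$T=(s+2+\varepsilon/2)/\varepsilon^4.$$
This $T$ is an affine function of the three old codes, with $O(w)$-bit integer coefficients. Since $s$ is within $\varepsilon/2$ of $[-1,B]$, we have $0\le T\le(B+3)B^{12k}<B^{14k}$. So $T$ fits in a field, and the arithmetic operation applies.

A *route* of length $k$ is a sequence of $k$ child numbers, written in base 4 using $2k$ bits. Nodes are stored in a table indexed by their depth and their route from the root.

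### The recursion

$\mathrm{Descend}(k,\mu,P)$ takes a list $P$ of $k$-packets at a node $\mu$ of depth at most $L-k$. For each packet it returns a *route word* with the same field layout. Field $j$ of this word holds a route of length $k$ from $\mu$ to a node that the packet's $j$-th query fits.

For $k=1$, compute $1+\operatorname{sgn}\tilde z$ in every field by two comparisons.

The recursive case uses a helper, $\mathrm{Half}(k,\mu,\nu,P)$. Here $k,\mu,\nu$ are as in Lemma 2, and $P$ is a list of $2k$-packets at $\mu$ whose queries all fit $\nu$.

> **Half.** Apply Lemma 2 to each packet. The new codes occupy only the lower halves of their fields. Pair up the packets, duplicating one if necessary. Interleave each pair into a $k$-packet at $\nu$ by forming $X+B^{7k}X'$ in each coordinate. Call $\mathrm{Descend}(k,\nu,\cdot)$ on these packets. Separate the even and odd fields of each returned word, obtaining one route word for each packet of $P$.

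With $g=L/(2k)$, the procedure $\mathrm{Descend}(2k,\mu,P)$ is as follows.

1. **Descend $k$ levels.** Call $\mathrm{Half}(k,\mu,\mu,P)$ to get a route word $R$ for each packet. Keep the original $2k$-packets.

2. **Regroup.** Compress each $R$ to a key of $2kg=L$ bits, and bucket the packets by key. Pad each nonempty bucket with duplicates until its size is a multiple of $g$. Cut it into blocks of $g$ packets, and transpose each block in all three coordinates.

   The $j$-th new packet of a block holds the $j$-th queries of the old packets. The old packets had equal keys, so these queries all have the same route, to some node $\nu$. Put the new packet in a list $P_\nu$, remembering its block and position.

3. **Descend $k$ more levels.** Call $\mathrm{Half}(k,\mu,\nu,P_\nu)$ for each of the $3^k$ nodes $\nu$ that are $k$ levels below $\mu$.

4. **Restore the order.** In each block, transpose the $g$ route words returned by step 3. Each original packet now has a word $R'$ holding the second halves of its routes. Discard the duplicates and return $4^kR+R'$ for each packet.

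Correctness follows by induction. Step 1 finds for each query a node $\nu$ that it fits, so Lemma 2 applies in step 3. Step 3 then finds a node $k$ levels below $\nu$ that the query fits.

### Proof of the Proposition

Consider a class with $n'$ queries. The exact triple $(u,v,z_{\rm root})$ is an $L$-sketch, so each query gives an $L$-packet in $O(1)$ time. Call $\mathrm{Descend}(L,\text{root},\cdot)$ on these packets and finish by Lemma 1.

A call on $N$ packets spends $O(N\lg L)+2^{O(L)}$ time outside its recursive calls. The second term covers the buckets, duplicates, masks and coefficients.

Apart from duplicates, the call passes $N/2$ packets to Descend in step 1, and a total of $N/2$ in step 3. **Thus its recursive calls together receive at most $N+2^{O(L)}$ packets.**

Let $C(k)$ count the calls in an execution of $\mathrm{Descend}(k,\cdot,\cdot)$. Then $C(1)=1$ and
$$C(2k)\le1+(1+3^k)C(k)\le5^kC(k),$$
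so $C(L)\le5^L$. All the additive terms above therefore sum to $2^{O(L)}$.

It follows that each of the $1+\lg L$ recursion levels handles at most $n'+2^{O(L)}$ packets. The time for the class is $O(n'\lg^2L)+2^{O(L)}$. Summing over the $\ell^2$ classes, and using $L=O(\lg m)$, gives $O(n(\lg\lg m)^2+m^c)$. ∎

## 6. Proof of the Theorem

We may take $c$ to be a power of two. Consider a subproblem with $n'$ queries and fewer than $2^e$ segments. Initially $e=e_0=\lceil\lg(m+1)\rceil$, and the case $e=0$ is trivial.

For $e>0$, put $e'=e-\lceil e/(2c)\rceil$ and select every $2^{e'}$-th segment. Fewer than $2^{e-e'}$ segments are selected, and $2^{c(e-e')}=O(2^{e/2})$. So the Proposition distributes the queries among the resulting gaps in time
$$O\big(n'(\lg\lg m)^2+2^{e/2}\big).$$
There are at most $2^{e-e'}$ gaps, each with fewer than $2^{e'}$ segments. Recurse in each gap with parameter $e'$.

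The parameter shrinks by a constant factor at each level, so there are $O(\lg\lg m)$ levels. Each query occurs once per level. The level with parameter $e$ has at most $2^{e_0-e}$ subproblems. The total time is therefore
$$O\Big(n(\lg\lg m)^3+\sum_{e\ge0}2^{e_0-e/2}\Big)=O\big(n(\lg\lg m)^3+m\big).\qquad∎$$

## 7. Extensions

**Higher dimensions.** Fix $d$, and consider sorted hyperplanes in $\mathbb R^d$ that do not cross inside a vertical prism over a simplex. Each is given by its integer heights on the $d$ vertical edges. Replace $(a_i,b_i)$ by these heights, and $(\Delta-x,x)$ by the query's unnormalized barycentric coordinates. Then (1) holds with $\delta_{ij}$ equal to the sum of the $d$ absolute height differences.

There are now $\ell^d$ classes, and sketches have $d+1$ entries. The constant 5 in Lemma 2 becomes $d+3$, so we increase $h$ by a constant to ensure $B^2\ge2(d+3)$. Nothing else changes. The Theorem thus holds in every fixed dimension, without the extra factor $\lg^{1+o(1)}w$ in [3].

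**Rational coordinates.** With integer division, $O(w)$-bit rational inputs can be handled too. After clearing a query's denominators, each test has the form $t-ua_i-vb_i\ge0$, with integers $t,u,v$ and $u,v\ge0$. A negative left side has absolute value at least $2^{-O(w)}$. Rounding all $a_i,b_i$ down to a sufficiently large $O(w)$ number of fractional bits therefore changes no test and keeps the segments distinct. Now scale to integers.

**Applications.** The applications in [3, §1.2] come from reductions in [2] that use a slab algorithm as a black box. In particular, offline point location in a connected planar subdivision with $m$ edges reduces deterministically to the slab problem. The reduction loses a factor $O(\lg\lg m)$ per query and adds $O(m)$ time. Our Theorem therefore gives $O(n(\lg\lg m)^4+m)$ time for that problem. The randomized reduction from three-dimensional convex hulls to point location [2] then gives expected time $n(\lg\lg n)^{O(1)}$.
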